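\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}

\title{Axial Symmetry and Uniqueness of Minimizers of the Onsager Functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Onsager's theory of liquid crystals, the orientations of thin hard rods are distributed so as to minimize a free energy whose interaction kernel is the sine of the angle between two rods. Since 1949 the minimizers have commonly been assumed to be axially symmetric. This has been proved for the quadratic Maier--Saupe approximation of the kernel, while the Onsager kernel itself is known to admit critical points without axial symmetry. We prove that, at every concentration and in every dimension $n\ge3$, each global minimizer is either uniform or axially symmetric and strictly decreasing away from its axis. We also show that the minimizers are totally ordered, and that the minimizer is unique up to rotation for all but finitely many concentrations. The Onsager potential can be written as a weighted integral of a \emph{cone transform} over the opening angle.
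\end{abstract}

\section{Introduction}

This paper concerns the equilibrium states of a suspension of long thin rods. At low concentration the rods point in all directions with equal probability (the \emph{isotropic} phase). At high concentration they align (the \emph{nematic} phase). Onsager \cite{Onsager} explained this by a competition between the entropy of the orientations and the volume that one rod makes inaccessible to another. For rods of length $L$ and diameter $D\ll L$ with directions $\beta$ and $\omega$, this volume is $2L^2D|\beta\wedge\omega|$ to leading order, where
$$|\beta\wedge\omega|=\sqrt{1-(\beta\cdot\omega)^2}.$$
The equilibrium density $\rho$ of the orientations then minimizes the \emph{Onsager functional}
\begin{equation}\label{energy}
E_\lambda(\rho)=\int_{S^{n-1}}\rho\log\rho\,d\omega+\frac\lambda2\int_{S^{n-1}}\int_{S^{n-1}}|\beta\wedge\omega|\rho(\beta)\rho(\omega)\,d\beta\,d\omega .
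\end{equation}
Here $d\omega$ is the rotation invariant probability measure. In the physical case $n=3$, the parameter $\lambda$ is $2L^2D$ times the number of rods per unit volume.

Onsager used axially symmetric trial functions, and the same symmetry is assumed in much of the later work, e.g. in the bifurcation analysis \cite{KR}. Whether the minimizers actually have this symmetry is a long-standing question. The Riesz rearrangement inequality on the sphere does not answer it, since the kernel is not a monotone function of the distance.

Much is known when the sine is replaced by its square, the Maier--Saupe kernel. The equilibrium equation is then finite-dimensional, and for $n=3$ all its solutions are axially symmetric \cite{FS,LZZ,ZWFW}. For the Onsager kernel, the planar problem is studied in \cite{CLW,NY}. In the case $n=3$, Vollmer \cite{Vollmer} found all bifurcation points of the isotropic state and proved that the first bifurcation is transcritical and axially symmetric. This describes solutions close to the isotropic one, whereas the minimizers leave that state by a jump. Ball \cite{Ball} proved that \eqref{energy} has critical points that are \emph{not} axially symmetric, and many such points were computed in \cite{YZZ}. Thus the symmetry cannot follow from the equilibrium equation alone. We are not aware of an earlier proof of the symmetry, or of the uniqueness, of nematic minimizers of \eqref{energy}.

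We prove that every global minimizer is axially symmetric, for all $\lambda>0$ and $n\ge3$, and that it is unique up to rotation unless $\lambda$ belongs to a finite set.

The sine kernel also appears in Compton camera imaging. Terzioglu \cite{T} inverts the cone transform by integrating it over the opening angle $\psi$ against a weight. The weight $\sin\psi$ produces the cosine transform of the Radon transform, and the cosine transform is then removed with the help of the Laplace--Beltrami operator. The potential in \eqref{energy} is exactly such an integral. The Laplace--Beltrami operator also trades the weight $\sin\psi$ for $1/\sin\psi$, and this gives a comparison principle on which our ordering and uniqueness results rest. For the symmetry we decompose $\sin\psi$ into the weights $\cos^{2k}\psi$ and use the positivity behind the first Griffiths inequality for ferromagnets \cite{Griffiths,Ginibre}, whose equality case we exploit in all orthonormal frames at once.

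Section 2 introduces the weighted integrals and a dual form of the minimization problem. Section 3 relates the potential to the cosine and Funk transforms and derives the comparison principle. The symmetry theorem (Theorem \ref{symmetry}) is proved in Section 4, and the ordering of minimizers (Theorem \ref{ordering}) in Section 5. Section 6 treats the phase transition and uniqueness (Theorem \ref{transition}). Three technical proofs are postponed to Section 7.

\section{Definition and Basic Properties of the Onsager Potential}

Throughout, $n\ge3$ and $\lambda>0$. Integrals without limits are taken over $S^{n-1}$ with respect to $d\omega$, and $\langle f,g\rangle=\int fg$. A \emph{density} is a function $\rho\ge0$ with $\int\rho=1$, and $\Ent\rho=\int\rho\log\rho$. A \emph{minimizer} always means a global minimizer of $E_\lambda$ among all densities.

For $\beta\in S^{n-1}$, let $d_\beta\xi$ be the invariant probability measure on $S^{n-1}\cap\beta^\perp$. For a function $f$ on the sphere and $\psi\in(0,\pi)$, put
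$$Cf(\beta,\psi)=\frac{|S^{n-2}|}{|S^{n-1}|}(\sin\psi)^{n-2}\int_{S^{n-1}\cap\beta^\perp}f(\beta\cos\psi+\xi\sin\psi)\,d_\beta\xi .$$
This is the cone transform of \cite{T}, with the vertex at the origin, of $f(x/|x|)$ times a suitably normalized radial function. In polar coordinates about $\beta$, one has for a weight $k$
$$\int_0^\pi Cf(\beta,\psi)k(\cos\psi)\,d\psi=\int k(\beta\cdot\omega)f(\omega)\,d\omega .$$
We use three kinds of weights:
\begin{gather*}
Uf(\beta)=\int_0^\pi Cf(\beta,\psi)\sin\psi\,d\psi,\qquad
Vf(\beta)=\int_0^\pi Cf(\beta,\psi)\frac{d\psi}{\sin\psi},\\
M_kf(\beta)=\int_0^\pi Cf(\beta,\psi)\cos^{2k}\psi\,d\psi .
\end{gather*}
These operators have integrable kernels, are self-adjoint, and commute with rotations. We call $U\rho$ the \emph{Onsager potential}, since $E_\lambda(\rho)=\Ent\rho+\frac\lambda2\langle\rho,U\rho\rangle$.

The quantity $\sqrt2\,|\beta\wedge\omega|$ is the Hilbert--Schmidt distance between the matrices $\beta\beta^T$ and $\omega\omega^T$. Hence $|\beta\wedge\omega|$ satisfies the triangle inequality, and the potential of a density is $1$-Lipschitz with values in $[0,1]$.

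Let $a_k=\binom{2k}{k}4^{-k}/(2k-1)$ for $k\ge1$. These numbers are positive and have sum $1$. The binomial series for $(1-t^2)^{\pm1/2}$ give
\begin{equation}\label{series}
Uf=\int f-\sum_{k\ge1}a_kM_kf,\qquad Vf=\int f+\sum_{k\ge1}(2k-1)a_kM_kf .
\end{equation}
For bounded $f$ both series converge uniformly, because $|M_kf|\le\|f\|_\infty M_k1$ and $V1<\infty$.

Fix any orthonormal coordinates in $\R^n$. For a multi-index $\alpha$ with $|\alpha|=2k\ge2$, put
$$c_\alpha=a_k\frac{(2k)!}{\alpha!},\qquad \varphi_\alpha(\omega)=\sqrt{c_\alpha}\,\omega^\alpha,\qquad m_\alpha(\rho)=\int\omega^\alpha\rho(\omega)\,d\omega .$$
By the multinomial theorem, $\varphi=(\varphi_\alpha)$ satisfies $\varphi(\beta)\cdot\varphi(\omega)=1-|\beta\wedge\omega|$. So $\varphi$ maps $S^{n-1}$ continuously into the unit sphere of $\ell^2$. For a density $\rho$, the vector $b(\rho)=\int\varphi\rho=(\sqrt{c_\alpha}\,m_\alpha(\rho))$ has norm at most $1$, and
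\begin{equation}\label{features}
U\rho=1-b(\rho)\cdot\varphi,\qquad \langle\rho,U\rho\rangle=1-\|b(\rho)\|^2 .
\end{equation}
For $b\in\ell^2$, we define
$$Z(b)=\int e^{\lambda b\cdot\varphi},\qquad \rho_b=\frac{e^{\lambda b\cdot\varphi}}{Z(b)},\qquad \Phi_\lambda(b)=\frac\lambda2(1+\|b\|^2)-\log Z(b).$$
The next lemma collects standard facts of mean field theory (cf. \cite{Vollmer,Ball}).

\begin{lemma}\label{basic}
\begin{enumerate}
\item Minimizers exist, and $\min E_\lambda=\min\Phi_\lambda$. If $\rho$ is a minimizer, then $b(\rho)$ minimizes $\Phi_\lambda$ and
\begin{equation}\label{EL}
\rho=e^{-\lambda U\rho}\Big/\int e^{-\lambda U\rho}.
\end{equation}
\item Every minimizer is positive, even and smooth.
\item If $\rho_j$ minimizes $E_{\lambda_j}$ and $\lambda_j\to\lambda$, then a subsequence converges uniformly to a minimizer of $E_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
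A minimizing sequence has bounded entropy, so a subsequence converges weakly in $L^1$. The entropy is weakly lower semicontinuous and the potentials converge uniformly. Thus the limit is a minimizer.

By \eqref{features}, for every $b$ and every density $\rho$ of finite entropy,
$$E_\lambda(\rho)+\frac\lambda2\|b-b(\rho)\|^2=\Phi_\lambda(b)+\int\rho\log\frac{\rho}{\rho_b}.$$
The last integral is nonnegative and vanishes only for $\rho=\rho_b$. The choice $\rho=\rho_b$ shows that $\Phi_\lambda(b)\ge\min E_\lambda$ for all $b$. If now $\rho$ is a minimizer and $b=b(\rho)$, we get $\Phi_\lambda(b)=\min E_\lambda$ and $\rho=\rho_b$, which is \eqref{EL}.

The kernel of $U$ is even, and its gradient is bounded and continuous for $\omega\ne\pm\beta$. So $U$ maps bounded functions to even $C^1$ functions. As it commutes with rotations, it maps $C^j$ to $C^{j+1}$. This and \eqref{EL} give (2). By \eqref{EL}, the functions $\rho_j$ in (3) are uniformly bounded and uniformly Lipschitz, and (3) follows from the Arzel\`a--Ascoli theorem.
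\end{proof}

\section{Relation of the Potential with Cosine and Funk Transforms}

The cosine and Funk transforms are
$$\mathfrak{C}f(\beta)=\int|\beta\cdot\omega|f(\omega)\,d\omega,\qquad Ff(\beta)=\int_{S^{n-1}\cap\beta^\perp}f(\xi)\,d_\beta\xi .$$
Both are self-adjoint. We write $\Delta_S$ for the Laplace--Beltrami operator, and denote the constants $U1$ and $\mathfrak C1$ by $s$ and $\gamma$.

The following relations are known. The first is \cite[Theorem 5]{T} in our notation, and the second is the limiting case $\psi_0=0$ of \cite[Lemma 23]{T}. We include a short proof.

\begin{theorem}\label{relations}
For $f\in C^\infty(S^{n-1})$,
\begin{equation}\label{sine}
Uf=\frac s\gamma\,\mathfrak CFf,\qquad Vf=\frac{(n-1)s}{n-2}F^2f,
\end{equation}
and consequently
\begin{equation}\label{poisson}
(\Delta_S+n-1)Uf=(n-1)sF^2f=(n-2)Vf .
\end{equation}
\end{theorem}

\begin{proof}
The mean of $|\beta\cdot\xi|$ over $\xi\in S^{n-1}\cap\omega^\perp$ is a constant times the length of the projection of $\beta$ onto $\omega^\perp$, which is $|\beta\wedge\omega|$. Since $F$ is self-adjoint, $\mathfrak CF$ is a multiple of $U$.

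Next, $F^2f(\beta)$ is the expectation of $f(\omega)$, where $\xi$ is uniform on $S^{n-1}\cap\beta^\perp$ and then $\omega$ is uniform on $S^{n-1}\cap\xi^\perp$. The latter sphere contains $\beta$, so the angle $\psi$ between $\omega$ and $\beta$ has density proportional to $(\sin\psi)^{n-3}$. The law of $\omega$ is also invariant under rotations fixing $\beta$. Hence $F^2$ is a multiple of $V$. Both constants are found by taking $f=1$, since $(n-2)V1=(n-1)U1$.

Finally, we use the classical identity $(\Delta_S+n-1)\mathfrak C=(n-1)\gamma F$ (see \cite{GW}). It expresses the fact that the Euclidean Laplacian of $|x\cdot\omega|$ is $2\delta(x\cdot\omega)$. Together with \eqref{sine}, it gives \eqref{poisson}.
\end{proof}

For functions $\eta,\zeta$ with mean zero, we put $B(\eta,\zeta)=-\langle\eta,U\zeta\rangle$. Then
\begin{equation}\label{centered}
E_\lambda(1+\eta)=\frac{\lambda s}2+\Ent(1+\eta)-\frac\lambda2B(\eta,\eta).
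\end{equation}

\begin{corollary}\label{spectrum}
Let $\lambda_*=(n^2-1)/s$. For $\eta\in L^2$ with mean zero,
$$0\le B(\eta,\eta)\le\|\eta\|_2^2/\lambda_*,$$
with equality on the right for spherical harmonics of degree $2$. For $n=3$, one has $\lambda_*=32/\pi$.
\end{corollary}

\begin{proof}
The operator $U$ annihilates odd functions. On spherical harmonics of even degree $l\ge2$, the operator $\Delta_S+n-1$ acts as $-(l-1)(l+n-1)$, and $F$ acts as
$$F_l=(-1)^{l/2}\frac{1\cdot3\cdots(l-1)}{(n-1)(n+1)\cdots(n+l-3)}$$
(see \cite{Groemer}). By \eqref{poisson}, $-U$ acts as $(n-1)sF_l^2/((l-1)(l+n-1))$. This number is positive, decreases in $l$, and equals $1/\lambda_*$ for $l=2$. For $n=3$, $s=\pi/4$.
\end{proof}

We now fix an axis $\nu\in S^{n-1}$ and put $\theta=\arccos|\omega\cdot\nu|\in[0,\pi/2]$. Functions of $\theta$ alone will be called \emph{axial}. For them,
$$\int f=\int_0^{\pi/2}f(\theta)w(\theta)\,d\theta,\qquad w(\theta)=\frac{2|S^{n-2}|}{|S^{n-1}|}(\sin\theta)^{n-2}.$$

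\begin{definition}
For a bounded axial function $\eta$, let
$$H_\eta(\theta)=2\int_0^\theta C\eta(\nu,\psi)\,d\psi=\int_0^\theta\eta(\psi)w(\psi)\,d\psi$$
be its mass inside the double cone of opening $\theta$. We denote by $\cP$ the set of all such $\eta$ with mean zero and $H_\eta\ge0$ on $[0,\pi/2]$.
\end{definition}

The set $\cP$ is a convex cone, and a sum of its elements vanishes only if each of them does. It contains all bounded nonincreasing functions of $\theta$ with mean zero. Our comparison principle reads as follows.

\begin{theorem}\label{comparison}
If $\eta\in\cP\setminus\{0\}$, then $U\eta$ is a strictly increasing function of $\theta$. Moreover, $B(\eta,\zeta)>0$ for all $\eta,\zeta\in\cP\setminus\{0\}$.
\end{theorem}

We need an elementary lemma, proved in Section \ref{aux1}.

\begin{lemma}\label{monotone}
Let $\phi\ge0$ be axial, continuous, nonincreasing in $\theta$ and not constant. Then every $M_k\phi$ is nonincreasing in $\theta$, and $M_1\phi$ is strictly decreasing.
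\end{lemma}

\begin{proof}[Proof of Theorem \ref{comparison}]
The quotient $H_\eta/w$ is bounded and nonnegative, so
$$\phi(\theta)=\int_\theta^{\pi/2}\frac{H_\eta(\psi)}{w(\psi)}\,d\psi$$
is Lipschitz and satisfies the assumptions of Lemma \ref{monotone}. Since $H_\eta$ vanishes at $0$ and $\pi/2$, for smooth axial $g$ we have
$$-\langle\phi,\Delta_Sg\rangle=\int_0^{\pi/2}\phi'g'w\,d\theta=-\int_0^{\pi/2}H_\eta g'\,d\theta=\langle\eta,g\rangle .$$
By averaging over the orthogonal maps that preserve the line $\R\nu$, the two outer expressions agree for all smooth $g$. We replace $g$ by $Ug$ and use \eqref{poisson}, self-adjointness and \eqref{series}. This yields
$$U\eta=(n-1)U\phi-(n-2)V\phi=\int\phi-\sum_{k\ge1}\big(n-1+(n-2)(2k-1)\big)a_kM_k\phi .$$
All coefficients in the sum are positive, so Lemma \ref{monotone} gives the first claim. The second follows from
$$B(\eta,\zeta)=\int_0^{\pi/2}H_\zeta\,(U\eta)'\,d\theta,$$
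because $H_\zeta\ge0$ is positive on some interval.
\end{proof}

\section{Axial Symmetry of Minimizers}

\begin{theorem}\label{symmetry}
Let $n\ge3$, $\lambda>0$, and let $\rho$ be a minimizer of $E_\lambda$. Then either $\rho=1$, or there is $\nu\in S^{n-1}$ such that $\rho(\omega)$ is a strictly increasing function of $|\omega\cdot\nu|$.
\end{theorem}

The proof rests on the following restriction on the signs of the moments $m_\alpha=m_\alpha(\rho)$. Its strength lies in the freedom to choose the coordinates.

\begin{prop}\label{signs}
Let $\rho$ be a minimizer, and choose any orthonormal coordinates. If $\alpha_1,\dots,\alpha_r$ are multi-indices of positive even length and all entries of $\alpha_1+\dots+\alpha_r$ are even, then
$$m_{\alpha_1}\cdots m_{\alpha_r}\ge0 .$$
\end{prop}

\begin{proof}
For $b\in\ell^2$, we have $\sum_\alpha|b_\alpha\varphi_\alpha(\omega)|\le\|b\|$. Hence the expansion
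\begin{equation}\label{expansion}
Z(b)=\sum_{r\ge0}\frac{\lambda^r}{r!}\sum_{\alpha_1,\dots,\alpha_r}\Big(\prod_{j=1}^r\sqrt{c_{\alpha_j}}\,b_{\alpha_j}\Big)\int\omega^{\alpha_1+\dots+\alpha_r}\,d\omega
\end{equation}
converges absolutely. The integral of a monomial over the sphere is positive if all its exponents are even, and zero otherwise.

Take $b=b(\rho)$ and $\tilde b=(|b_\alpha|)$. Passing from $b$ to $\tilde b$ replaces each term of \eqref{expansion} by its absolute value and preserves the norm. If one of the products in the statement were negative, we would have $Z(\tilde b)>Z(b)$, and so $\Phi_\lambda(\tilde b)<\Phi_\lambda(b)$. This contradicts Lemma \ref{basic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symmetry}]
The function $M_k\rho$ is the restriction to the sphere of the polynomial
$$p_k(x)=\int(x\cdot\omega)^{2k}\rho(\omega)\,d\omega=\sum_{|\alpha|=2k}\frac{(2k)!}{\alpha!}m_\alpha x^\alpha .$$
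If $\beta,\tau$ are orthonormal and we take them as the first two basis vectors, then
\begin{equation}\label{derivative}
\partial_\tau p_k(\beta)=2k\,m_{(2k-1,1,0,\dots,0)} .
\end{equation}

\emph{Step 1: the second moments.} Write $p_1(x)=Ax\cdot x$ with $A$ symmetric. Proposition \ref{signs} with $r=3$ gives
\begin{equation}\label{triple}
(Ae_1\cdot e_2)(Ae_1\cdot e_3)(Ae_2\cdot e_3)\ge0
\end{equation}
for every orthonormal triple $e_1,e_2,e_3$. Let $\mu_1\ge\dots\ge\mu_n$ be the eigenvalues of $A$, with orthonormal eigenvectors $v_1,\dots,v_n$. Choose
$$e_1=v_1\cos t+v_n\sin t,\qquad e_{2,3}=\frac{-v_1\sin t+v_n\cos t\pm v_2}{\sqrt2}.$$
Then
\begin{gather*}
Ae_1\cdot e_2=Ae_1\cdot e_3=-\frac{\mu_1-\mu_n}{\sqrt2}\sin t\cos t,\\
2Ae_2\cdot e_3=(\mu_1-\mu_2)\sin^2t-(\mu_2-\mu_n)\cos^2t .
\end{gather*}
If $\mu_2>\mu_n$, this violates \eqref{triple} for small $t>0$. Therefore $\mu_2=\dots=\mu_n$, and with $\nu=v_1$,
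$$p_1(x)=\mu_2|x|^2+(\mu_1-\mu_2)(x\cdot\nu)^2 .$$

\emph{Step 2: the case $\mu_1>\mu_2$.} By \eqref{derivative} and Proposition \ref{signs} with $r=2$,
$$\partial_\tau p_k(\beta)\,\partial_\tau p_1(\beta)\ge0\qquad\text{for all }\tau\perp\beta .$$
If the product of two linear forms is nonnegative and the second form is nonzero, then the first is a nonnegative multiple of the second. Hence, at each point with $0<|\beta\cdot\nu|<1$, the spherical gradient of $p_k$ is a nonnegative multiple of that of $(\beta\cdot\nu)^2$. The parallels $\{\beta\cdot\nu=\text{const}\}$ are connected and $p_k$ is even. So $M_k\rho$ is a nondecreasing function of $|\beta\cdot\nu|$, and it is strictly increasing for $k=1$. By \eqref{series} and \eqref{EL}, $\rho$ is a strictly increasing function of $|\beta\cdot\nu|$.

\emph{Step 3: the case $\mu_1=\mu_2$.} We show by induction that every $p_k$ is a multiple of $|x|^{2k}$. This holds for $k=1$. Let $k\ge2$, assume the claim for $k-1$, and choose any orthonormal coordinates. Let $q$ be the sum of those terms of $p_k$ that are odd in $x_1$ and in $x_2$, and even in all other variables.

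The Euclidean Laplacian preserves parity in each variable, and $\Delta p_k=2k(2k-1)p_{k-1}$ is even in all of them. Hence $\Delta q=0$. By Proposition \ref{signs} with $r=2$, the nonzero coefficients of $q$ all have the same sign, so no cancellation can occur in $\Delta q$. Each monomial of $q$ has degree at least $4$ and exactly two odd exponents. It therefore has an exponent at least $2$, and a nonzero Laplacian. We conclude that $q=0$.

By \eqref{derivative}, $\partial_\tau p_k(\beta)=0$ for all orthonormal pairs $\beta,\tau$. So $p_k$ is constant on the sphere, which completes the induction. Now $U\rho$ is constant by \eqref{series}, and $\rho=1$ by \eqref{EL}.
\end{proof}

\begin{remark}\label{general}
The values of the $a_k$ play no role in Lemma \ref{basic}(1) or in this section. Thus Theorem \ref{symmetry} holds for every kernel $a_0-\sum_{k=1}^Na_k(\beta\cdot\omega)^{2k}$, where $1\le N\le\infty$, the coefficients $a_k$ in the sum are positive, and $\sum a_k<\infty$. One rescales $\lambda$ so that this sum is $1$ and uses only the indices $k\le N$.
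\end{remark}

\section{Comparison of Minimizers}

By Theorem \ref{symmetry}, each minimizer can be rotated so that it is axial with respect to a fixed $\nu$ and nonincreasing in $\theta$. We call such minimizers \emph{aligned}.

\begin{theorem}\label{ordering}
Let $\lambda_0\le\lambda_1$, and let $\rho_0\ne\rho_1$ be aligned minimizers of $E_{\lambda_0}$ and $E_{\lambda_1}$. Then, after interchanging them if necessary in the case $\lambda_0=\lambda_1$, the ratio $\rho_1/\rho_0$ is strictly decreasing in $\theta$, and
$$\langle\rho_1,U\rho_1\rangle<\langle\rho_0,U\rho_0\rangle .$$
\end{theorem}

\begin{proof}
We use the exchange argument for submodular functionals (cf. \cite{Topkis}), which Theorem \ref{comparison} makes available. The functions $\eta_i=\rho_i-1$ belong to $\cP$. Let $J=\{\theta:H_{\eta_0}(\theta)>H_{\eta_1}(\theta)\}$ and
$$\zeta=(\rho_0-\rho_1)\mathbf 1_J,\qquad \tilde\zeta=\rho_1-\rho_0+\zeta .$$
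Then $H_\zeta=(H_{\eta_0}-H_{\eta_1})_+$ and $H_{\tilde\zeta}=(H_{\eta_1}-H_{\eta_0})_+$, so $\zeta,\tilde\zeta\in\cP$.

The functions $\rho_1+\zeta$ and $\rho_0-\zeta$ are obtained by exchanging the values of $\rho_0$ and $\rho_1$ on $J$. They are densities, and the sum of their entropies is $\Ent\rho_0+\Ent\rho_1$. By minimality and \eqref{centered},
\begin{align*}
0&\le E_{\lambda_1}(\rho_1+\zeta)-E_{\lambda_1}(\rho_1)+E_{\lambda_0}(\rho_0-\zeta)-E_{\lambda_0}(\rho_0)\\
&=-\frac{\lambda_1-\lambda_0}{2}B(2\eta_1+\zeta,\zeta)-\lambda_0B(\tilde\zeta,\zeta).
\end{align*}
By Theorem \ref{comparison}, both terms are nonpositive, so both vanish. If $\lambda_0<\lambda_1$, this forces $\zeta=0$. If $\lambda_0=\lambda_1$, it forces $\zeta=0$ or $\tilde\zeta=0$. Thus, after the permitted interchange, $\rho_1-\rho_0\in\cP\setminus\{0\}$.

By \eqref{EL},
$$\log(\rho_1/\rho_0)=\text{const}-U\big(\lambda_0(\rho_1-\rho_0)+(\lambda_1-\lambda_0)\eta_1\big),$$
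which is strictly decreasing by Theorem \ref{comparison}. The same theorem gives
\[\langle\rho_0,U\rho_0\rangle-\langle\rho_1,U\rho_1\rangle=B(\rho_1-\rho_0,\eta_0+\eta_1)>0 .\qedhere\]
\end{proof}

\section{The Phase Transition. Uniqueness of Minimizers}

\begin{theorem}\label{transition}
Let $n\ge3$.
\begin{enumerate}
\item There is $\lambda_c\in[1,\lambda_*)$ with the following properties. For $\lambda<\lambda_c$, the only minimizer is $\rho=1$. For $\lambda>\lambda_c$, no minimizer is constant. For $\lambda=\lambda_c$, there are both a constant and a nonconstant minimizer.
\item There is a finite set $\Lambda\subset[\lambda_c,\infty)$ such that, for $\lambda\notin\Lambda$, the minimizer of $E_\lambda$ is unique up to rotation.
\end{enumerate}
\end{theorem}

\begin{remark}
The first part is the usual consequence of a transcritical bifurcation (see \cite{KR,Vollmer}, and \cite{CP} for the analogous argument on the torus). We include it to complete the picture. The new assertion is the second one.
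\end{remark}

Put $G(\lambda)=\min E_\lambda-\lambda s/2$. The next two statements are proved in Sections \ref{aux2} and \ref{aux3}.

\begin{prop}\label{piecewise}
For each $R>1$, the function $G$ is differentiable at all but finitely many points of $[1,R]$.
\end{prop}

\begin{prop}\label{large}
For all sufficiently large $\lambda$, there is only one aligned minimizer.
\end{prop}

\begin{proof}[Proof of Theorem \ref{transition}]
By \eqref{centered}, $G(\lambda)$ is the minimum of $\Ent(1+\eta)-\frac\lambda2B(\eta,\eta)$ over bounded densities $1+\eta$. Hence $G$ is nonpositive, nonincreasing, concave and continuous. We have $B(\eta,\eta)\le\|\eta\|_1^2$, and Pinsker's inequality states that $\Ent(1+\eta)\ge\frac12\|\eta\|_1^2$. So $G(1)=0$. Let $\lambda_c=\sup\{\lambda:G(\lambda)=0\}$.

The function $Y=n(\omega\cdot\nu)^2-1$ is a spherical harmonic of degree $2$, and
$$\int Y^3=\frac{8(n-1)(n-2)}{(n+2)(n+4)}>0 .$$
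By Corollary \ref{spectrum},
$$\Ent(1+\varepsilon Y)-\frac{\lambda_*}{2}B(\varepsilon Y,\varepsilon Y)=-\frac{\varepsilon^3}{6}\int Y^3+O(\varepsilon^4).$$
Thus $G(\lambda_*)<0$ and $\lambda_c<\lambda_*$.

The constant density is a minimizer exactly when $G(\lambda)=0$, that is, for $\lambda\le\lambda_c$. A nonconstant minimizer $1+\eta$ with $\lambda<\lambda_c$ would satisfy $\frac\lambda2B(\eta,\eta)=\Ent(1+\eta)>0$. This would give $G(\lambda_c)<0$, which is false.

Now let $\lambda_j\downarrow\lambda_c$, and let $1+\eta_j$ be corresponding minimizers. By Lemma \ref{basic}, we may assume that they converge uniformly to a minimizer of $E_{\lambda_c}$. If this limit were constant, Corollary \ref{spectrum} would give
$$0>G(\lambda_j)\ge\frac12\Big(1+o(1)-\frac{\lambda_j}{\lambda_*}\Big)\|\eta_j\|_2^2,$$
which is impossible for large $j$. This proves (1).

If $\rho$ minimizes $E_\lambda$, then the affine function $t\mapsto E_t(\rho)-ts/2$ lies above $G$ and touches it at $\lambda$. So, if $G'(\lambda)$ exists, all minimizers of $E_\lambda$ have the same value of $\langle\rho,U\rho\rangle$. By Theorem \ref{ordering}, there is then only one aligned minimizer. Part (2) now follows from part (1) and Propositions \ref{piecewise} and \ref{large}.
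\end{proof}

\begin{corollary}
For $n=3$, every equilibrium state of Onsager's model is isotropic or prolate uniaxial. For any choice of aligned minimizers, the order parameter $\frac12\int(3\cos^2\theta-1)\rho$ vanishes for $\lambda<\lambda_c$, has a jump at $\lambda_c<32/\pi$, and is strictly increasing for $\lambda>\lambda_c$.
\end{corollary}

\begin{proof}
A nonconstant density cannot satisfy \eqref{EL} for two values of $\lambda$. Also, if $\rho_1/\rho_0$ is strictly decreasing in $\theta$, then $\int(\rho_1-\rho_0)\cos^2\theta>0$. It remains to apply Theorems \ref{symmetry}, \ref{ordering} and \ref{transition}.
\end{proof}

\section{Proofs of the Auxiliary Statements}

\subsection{Proof of Lemma \ref{monotone}}\label{aux1}

Fix a unit vector $\xi\perp\nu$, and let $\beta=\nu\cos\theta+\xi\sin\theta$. Write the projection of $\omega$ onto the plane of $\nu$ and $\xi$ as $r(\nu\cos t+\xi\sin t)$. Under $d\omega$, the angle $t$ is uniform and independent of $r$. We have
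$$(\beta\cdot\omega)^{2k}=r^{2k}\cos^{2k}(\theta-t),$$
and $\phi(\omega)$ is a nondecreasing function of $r|\cos t|$. Hence $M_k\phi(\theta)$ is an average, over $r$, of convolutions on the circle $\R/\pi\mathbb Z$ of two nonnegative even functions that do not increase on $[0,\pi/2]$.

Each such function is a superposition of indicators of arcs centered at $0$. The length of the overlap of two arcs is a nonincreasing function of the distance between their centers. This proves the first claim.

The function $M_1\phi$ is an axial quadratic form, so $M_1\phi=c+c'\cos^2\theta$. Subtracting its mean from its value at $\nu$, we find
$$c'\Big(1-\frac1n\Big)=\int\Big(\cos^2\theta-\frac1n\Big)\phi .$$
The right side is the covariance of a strictly decreasing function of $\theta$ and a nonconstant nonincreasing one. So $c'>0$.\qed

\subsection{Proof of Proposition \ref{piecewise}}\label{aux2}

Choose $N$ such that $\varepsilon=\sum_{k>N}a_k<1/(2R)$. Split $b=(b',b'')$ and $\varphi=(\varphi',\varphi'')$, where the first parts consist of the finitely many coordinates with $|\alpha|\le2N$. Then $\|\varphi''(\omega)\|^2=\varepsilon$ for all $\omega$.

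The function $\Phi_\lambda(b)$ is real analytic in $(\lambda,b)$. Its Hessian with respect to $b''$ is
$$\lambda I-\lambda^2\operatorname{Cov}_{\rho_b}(\varphi'')\ge\lambda(1-\lambda\varepsilon)I .$$
Thus, for $0<\lambda<2R$ and each $b'$, there is a unique minimizing $b''$. It depends analytically on $(\lambda,b')$, by the analytic implicit function theorem. So $\Psi(\lambda,b')=\min_{b''}\Phi_\lambda(b',b'')$ is a real analytic function of finitely many variables. By Lemma \ref{basic},
$$G(\lambda)=\min_{\|b'\|\le1}\Psi(\lambda,b')-\frac{\lambda s}{2},\qquad 1\le\lambda\le R .$$

This formula shows that $G|_{[1,R]}$ is definable in the structure $\R_{\mathrm{an}}$, the real field with restrictions of analytic functions to compact boxes. This structure is o-minimal, and a function of one variable definable in an o-minimal structure is of class $C^1$ outside a finite set (see \cite{DM} for both facts).\qed

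\subsection{Proof of Proposition \ref{large}}\label{aux3}

Let $\lambda\ge1$. The constants implied by $\lesssim$ and $\asymp$ depend only on $n$.

\emph{Step 1: the size of a minimizer.} We claim that every aligned minimizer satisfies
\begin{equation}\label{size}
\rho\asymp\lambda^{n-1}e^{-\lambda\sin\theta}.
\end{equation}
Put $z(t)=\int e^{-t\sin\theta}$, so that $z(t)\asymp t^{1-n}$ for $t\ge1/4$. For the density $\tilde\rho=e^{-\lambda\sin\theta}/z(\lambda)$, the triangle inequality gives $\langle\tilde\rho,U\tilde\rho\rangle\le2\int\tilde\rho\sin\theta$. Hence
$$E_\lambda(\rho)\le E_\lambda(\tilde\rho)\le-\log z(\lambda).$$

Let $\mu=U\rho(\nu)=\int\rho\sin\theta$. By \eqref{EL}, $U\rho$ attains its minimum at $\nu$, so $\langle\rho,U\rho\rangle\ge\mu$. Jensen's inequality gives $\Ent\rho\ge-\lambda\mu/4-\log z(\lambda/4)$. Therefore
$$\frac{\lambda\mu}{4}\le\log\frac{z(\lambda/4)}{z(\lambda)}\lesssim1 .$$
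The triangle inequality also yields $|U\rho-\sin\theta|\le\mu$. Now \eqref{size} follows from \eqref{EL}.

\emph{Step 2: relations between two minimizers.} Suppose that $\rho_0\ne\rho_1$ are aligned minimizers of $E_\lambda$, numbered as in Theorem \ref{ordering}. Let $u_i=U\rho_i$. Since $U$ is self-adjoint and commutes with $\Delta_S$, we have $\langle\Delta_S\rho_0,u_1\rangle=\langle\Delta_S\rho_1,u_0\rangle$. We integrate by parts and use $\rho_i'=-\lambda\rho_iu_i'$ to obtain
\begin{equation}\label{two}
\int_0^{\pi/2}(\rho_1-\rho_0)\,u_0'u_1'\,w\,d\theta=0 .
\end{equation}

Let $\delta=\max|\log(\rho_1/\rho_0)|>0$. By \eqref{size}, $\delta\lesssim1$ and
\begin{equation}\label{upper}
|\rho_1-\rho_0|\lesssim\delta\lambda^{n-1}e^{-\lambda\sin\theta}.
\end{equation}
The function $\log(\rho_1/\rho_0)=\text{const}-\lambda(u_1-u_0)$ vanishes somewhere, so $\delta\le2\lambda\max|u_1-u_0|$. Also,
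$$(u_1-u_0)(\beta)=\int\big(|\beta\wedge\omega|-|\beta\wedge\nu|\big)(\rho_1-\rho_0)(\omega)\,d\omega .$$
Consequently,
\begin{equation}\label{lower}
\delta\le2\lambda\int|\rho_1-\rho_0|\sin\theta .
\end{equation}

\emph{Step 3: rescaling.} Assume that such pairs exist along a sequence $\lambda\to\infty$. For $0<r<\pi\lambda/2$, put
$$g_i(r)=\lambda^{-1}(\rho_iw)(r/\lambda),\qquad h=\frac{g_1-g_0}{\delta},$$
and extend these functions by zero to $(0,\infty)$. The $g_i$ are probability densities. By \eqref{size}, \eqref{upper} and \eqref{lower},
$$g_i+|h|\lesssim r^{n-2}e^{-2r/\pi},\qquad\int_0^\infty h\,dr=0,\qquad\int_0^\infty r|h|\,dr\ge\frac12 .$$
By Theorem \ref{ordering}, there is $r_0$ such that $|h|=h\operatorname{sgn}(r_0-r)$.

Along a subsequence, $g_i\to\bar g_i$ and $h\to\bar h$ weakly in $L^1((1+r)dr)$, and $r_0\to\bar r\in[0,\infty]$. The $\bar g_i$ are probability densities. The function $\bar h$ is nonnegative on $(0,\bar r)$, nonpositive on $(\bar r,\infty)$, and has integral zero. Because of the common majorant,
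$$\int_0^\infty r\bar h\operatorname{sgn}(\bar r-r)\,dr\ge\frac12 .$$
So $\bar h\ne0$, and hence $0<\bar r<\infty$.

Next, let $v_i(r)=\lambda u_i(r/\lambda)$, where $u_i$ is extended as an even $\pi$-periodic function. Fix a unit vector $\xi_0\perp\nu$. For
$$\beta=\nu\cos\frac r\lambda+\xi_0\sin\frac r\lambda,\qquad\omega=\nu\cos\frac t\lambda+\xi\sin\frac t\lambda,\qquad\xi\in S^{n-1}\cap\nu^\perp,$$
the quantity $\lambda|\beta\wedge\omega|$ is at most $|r|+|t|$ and tends to $|r\xi_0-t\xi|$ locally uniformly. Therefore, for every real $r$,
$$v_i(r)\to\bar v_i(r)=\int_0^\infty\int_{S^{n-1}\cap\nu^\perp}|r\xi_0-t\xi|\,\bar g_i(t)\,d_\nu\xi\,dt .$$
For $t>0$ and $\xi\ne\pm\xi_0$, the function $r\mapsto|r\xi_0-t\xi|$ is smooth, $1$-Lipschitz and strictly convex. Since $n\ge3$, it follows that the even function $\bar v_i$ is $C^1$ and strictly convex. Thus $p=\bar v_0'\bar v_1'$ is strictly increasing on $(0,\infty)$.

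By \eqref{sine}, $u_i$ is the cosine transform of a positive function, so its $1$-homogeneous extension is convex. This gives $u_i''+u_i\ge0$, and so $v_i+r^2/(2\lambda)$ is convex. Pointwise convergence of convex functions to a differentiable limit implies convergence of their derivatives. Hence $v_i'\to\bar v_i'$ pointwise, while $|v_i'|\le1$.

Identity \eqref{two} reads $\int_0^\infty hv_0'v_1'\,dr=0$. Passing to the limit, and using $\int_0^\infty\bar h\,dr=0$, we get
$$\int_0^\infty\bar h(r)\big(p(r)-p(\bar r)\big)\,dr=0 .$$
The integrand is nonpositive, and it is negative on a set of positive measure. This contradiction finishes the proof.\qed

\section{Conclusions and Remarks}

We have shown that the axial symmetry assumed in Onsager's theory holds for all global minimizers, at every concentration. The comparison principle then orders the minimizers and leads to their uniqueness outside a finite set of concentrations.

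We end with three comments on the scope of the results.
\begin{itemize}
\item Proposition \ref{signs} compares a minimizer with a state that need not be close to it. The argument therefore says nothing about local minimizers. For arbitrary critical points, the symmetry is false \cite{Ball}.
\item The set $\Lambda$ in Theorem \ref{transition} necessarily contains $\lambda_c$. We expect that one can take $\Lambda=\{\lambda_c\}$, but we have not proved this. By Theorem \ref{ordering}, any further failure of uniqueness would be a jump from one uniaxial state to a more concentrated one.
\item Theorem \ref{symmetry} also applies when the concentration is allowed to vary, as in the description of coexisting phases. Indeed, the orientation density of each such phase minimizes \eqref{energy} at the concentration of that phase.
\end{itemize}

\end{document}
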